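\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\hd}{hd}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hess}{Hess}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb{R}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}\newcommand{\la}{\lambda}
\newcommand{\bs}{\backslash}\newcommand{\mf}{\mathfrak}
\newcommand{\m}{\mathsf{m}}\newcommand{\Nn}{\mathcal{N}}

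\begin{document}

\title{\textbf{A gap of positive proportion for the homological \\ dimension of discrete subgroups of $\mathrm{SL}_n(\mathbb{R})$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that there is a constant $c>0$ such that, for all large $n$, a discrete, torsion-free, Zariski dense subgroup of $\SL_n(\R)$ either is a lattice or has homological dimension at most $(1-c)\dim X$, where $X$ is the symmetric space. The gap is thus quadratic in the rank. No finiteness property is assumed, and parabolic elements are allowed. When there are none, one can take $c=1/10$. As an application we describe the subgroups of large homological dimension in every cocompact lattice of $\SL_n(\R)$.
\end{abstract}

\section{Introduction}

Let $G$ be a simple Lie group of real rank $r$ with symmetric space $X$. A discrete, torsion-free subgroup $\Gamma<G$ has homological dimension $\hd(\Gamma)\le\dim X$, and by Borel--Serre \cite{BS} a lattice comes within $r$ of this bound. How close can a group of infinite covolume come? For real hyperbolic space, Kapovich \cite{Kap} bounded $\hd(\Gamma)$ in terms of the critical exponent. Connell, Farb and McReynolds \cite{CFM} developed his method to show that finitely generated non-lattices without parabolic elements miss $\dim X$ by at least $2$ in $\Sp(n,1)$, and by at least $4$ in $\mathrm{F}_4^{-20}$.

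In higher rank, Connell, McReynolds and Wang \cite{CMW1,CMW2}, using also an estimate of Fr\k{a}czyk--Lowe \cite{FLowe}, found a gap of $r/8$ for Zariski dense non-lattices. They assume a lower bound on the injectivity radius and a condition on the growth of $\Gamma$. They conjectured that, for finitely generated groups, the gap is at least $r$ without these two hypotheses, and asked whether it is strictly larger.

In this paper we show that for $\SL_n(\R)$ the gap has order $r^2$. It is a definite fraction of the dimension of $X$.

\subsection{Results}

From now on $G=\SL_n(\R)$, so that $r=n-1$ and $X$ has dimension
\[ N=N_n=(n-1)(n+2)/2 .\]
An element of $G$ is \textbf{parabolic} if it is not diagonalizable over $\C$. We write $\hd(\Gamma)$ for the largest $p$ such that $H_p(\Gamma;V)\neq0$ for some $\Gamma$--module $V$.

\begin{thm}[{\bf Homology vanishing theorem}]\label{main}
There are constants $c>0$ and $n_0$ with the following property. Let $n\ge n_0$, and let $\Gamma<\SL_n(\R)$ be discrete, torsion-free, Zariski dense and of infinite covolume. Let $V$ be any $\Gamma$--module.
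\begin{enumerate}
\item[(a)] $H_p(\Gamma;V)=0$ for all $p>(1-c)N$.
\item[(b)] If $\Gamma$ has no parabolic elements, then $H_p(\Gamma;V)=0$ for all $p>\frac{9}{10}N$.
\end{enumerate}
\end{thm}

Together with \cite{BS} and Margulis's arithmeticity theorem, this says that dimension alone detects arithmeticity.

\begin{cor}[{\bf Homological arithmeticity}]\label{arith}
For $n$ large, the following are equivalent for a discrete, torsion-free, Zariski dense subgroup $\Gamma<\SL_n(\R)$:
\[ \hd(\Gamma)>(1-c)N;\qquad \hd(\Gamma)\ge N-r;\qquad \Gamma\text{ is an arithmetic lattice}.\]
\end{cor}

The \textbf{homological dimension spectrum} of a group, a notion raised in \cite{CFM}, is the set of homological dimensions of its subgroups. For cocompact lattices we can describe the top of this set. By $\SL_m(\R)<G$ we mean the upper left block.

\begin{cor}[{\bf The top of the spectrum}]\label{spectrum}
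Let $n$ be large, let $\Lambda<\SL_n(\R)$ be a torsion-free cocompact lattice, and let $\Gamma<\Lambda$ be any subgroup with $\hd(\Gamma)>\frac9{10}N$. Then for some $m>0.89n$ the group $\Gamma$ has a normal subgroup which is a cocompact lattice in a conjugate of $\SL_m(\R)$, and
\[ N_m\le\hd(\Gamma)\le N_m+\tfrac12(n-m)(n-m+1).\]
If $\Lambda$ lies in the norm one group of a division algebra of degree $n$ over $\Q$, then $\Gamma$ has finite index in $\Lambda$.
\end{cor}

So the spectrum of $\Lambda$ omits the interval $\big(N_{n-j}+\frac12j(j+1),\,N_{n-j+1}\big)$ for every $1\le j\le\sqrt n$. In the division algebra case it omits all of $(\frac9{10}N,N)$.

\begin{rem}\quad
\begin{enumerate}
\item For $\SL_n(\R)$ with $n$ large, these results prove Conjectures 1 and 2 of \cite{CMW2} and answer its Question 1 affirmatively. A proportional gap was obtained in \cite{CMW2} for groups with regular limit cone and injectivity radius bounded below. For Anosov groups there are much stronger bounds, due to Canary--Tsouvalas \cite{CT}.
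\item Zariski density cannot be dropped from Theorem~\ref{main}. The group of upper unitriangular integer matrices has homological dimension $N-r$.
\item The constant $c$ produced by the proof is very small, and we do not expect $\frac9{10}$ to be sharp. We prove nothing here for small $n$ or for other simple groups.
\end{enumerate}
\end{rem}

\subsection{Growth, width and unipotent subgroups}

Let $\mu(g)$ be the decreasing list of logarithms of the singular values of $g\in G$. Let $\rho$ be the vector with entries $\rho_i=\frac{n+1}2-i$, viewed as a linear form. The proof of Theorem~\ref{main} has three steps. The first two follow the plan of \cite{Kap,CFM,CMW1}.

\medskip\noindent
{\bf Step 1 (Slow growth): } We need the following substitute for Corlette's gap theorem.

\begin{thm}[{\bf The growth bound}]\label{growth}
Let $n\ge10$, and let $\Gamma<G$ be discrete, Zariski dense and of infinite covolume. Then
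\[ \sum_{\gamma\in\Gamma}e^{-t\rho(\mu(\gamma))}<\infty\qquad\text{for all }t>\tfrac32+\tfrac9n.\]
\end{thm}

Lattices have exponent $2$, and the bounds that come from property (T) \cite{Quint,LO} give $2-O(1/n)$. Like Lutsko--Weich--Wolf \cite{LWW}, we read growth from the spherical spectrum of $L^2(\Gamma\bs G)$. If $\Gamma$ grows too fast, Vogan's classification makes its leading exponents rigid, and this produces a finite measure of Bowen--Margulis--Sullivan type on $\Gamma\bs G$. The high entropy method then shows that $\Gamma$ is a lattice. This last idea is due to Fr\k{a}czyk--Lee \cite{FLee}; see also \cite{EFLO}.

\smallskip\noindent
{\bf Step 2 (Cycles of small width): } Slow growth gives a version of the natural flow of \cite{CMW1} that contracts $k$--dimensional volume, for some $k$ slightly below $\frac9{10}N$. We keep track of Hausdorff content instead of mass. In the spirit of Gromov's vanishing theorem \cite{Gro}, every homology class then comes from a complex of virtually nilpotent groups of dimension less than $k$. This proves (b).

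\smallskip\noindent
{\bf Step 3 (Large unipotent subgroups): } Nilpotent subgroups can have dimension close to $N$, so (a) needs more. From a class of very high degree we extract a lattice in a large unipotent group that has a large normalizer in $\Gamma$. This group need not be horospherical, and $\Gamma$ is not given inside any arithmetic group. We prove that $\Gamma$ is nevertheless a lattice (Proposition~\ref{criterion}). The proof rests on the theorem of Oh \cite{Oh} and Benoist--Miquel \cite{BM} about horospherical lattices. Its commutator arguments are in the tradition of Venkataramana \cite{Ven}.

\paragraph{Layout.}
Theorem~\ref{growth} is proved in \S\ref{S:growth}, and Step 2 is carried out in \S\ref{S:width}. In \S\ref{S:proof} we prove Theorem~\ref{main}, assuming Proposition~\ref{criterion}. Corollary~\ref{spectrum} is proved in \S\ref{S:spectrum}, and Proposition~\ref{criterion} in \S\ref{S:criterion}.

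\section{The main growth estimate}\label{S:growth}

\subsection{Spherical functions}

Let $K=\SO(n)$ and $M=\Gamma\bs G/K$. Let $\mf a$ be the space of traceless diagonal matrices with its dot product, and $\mf a^+$ the cone of those with decreasing entries. Let $H\colon G\to\mf a$ be the Iwasawa projection, and let $\varphi_\la(g)=\int_Ke^{(\la-\rho)H(g\xi)}d\xi$ be the spherical function with parameter $\la\in\C^n$. We always order the entries of $\la$ so that $\re\la_1\ge\dots\ge\re\la_n$.

The operators $(S_gf)(x)=\int_Kf(x\xi g)\,d\xi$ on $L^2(M)$ have a joint spectral decomposition
\[ S_g=\int_\Sigma\varphi_\la(g)\,d\Pi(\la),\]
where the support $\Sigma$ of $\Pi$ consists of parameters of unitary spherical representations. We use three facts.

\medskip\noindent
{\bf (S1)} If $\la^\sharp\in\mf a^+$ and $\re\la\le\la^\sharp$ as linear forms on $\mf a^+$, then for $v\in\mf a^+$
\[ |\varphi_\la(e^v)|\le\varphi_{\la^\sharp}(e^v)\le C(1+|v|)^Ce^{(\la^\sharp-\rho)(v)}.\]
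This is standard; see \cite[Ch.~IV]{Hel}.

\smallskip\noindent
{\bf (S2)} A \textbf{string} of length $m$ and center $z$ is the list $\big(z+\frac{m+1}2-i\big)_{1\le i\le m}$. By Vogan \cite{Vog}, a unitary spherical representation of $\GL_n(\R)$ is unitarily induced from unitary characters and Stein complementary series. Hence each $\la\in\Sigma$ is a disjoint union of strings with $|\re z|<\frac12$, and those with $\re z\ne0$ come in pairs of equal length with centers $z,-\bar z$. We fix such a decomposition of each $\la$. Note that $\re\la_i=-\re\la_{n+1-i}$, and that a string of length greater than $n/2$ has imaginary center.

\smallskip\noindent
{\bf (S3)} Let $Q^\pm=LU^\pm$ be the block upper and lower triangular subgroups with blocks of sizes $(1,1,n-4,1,1)$. Put
\[ \mf a_0=\{v=(v_1,v_2,0,\dots,0,-v_2,-v_1)\},\qquad A_0=\exp\mf a_0 .\]
For $v\in\mf a_0$, write $v\to\infty$ if $v_1-v_2\to\infty$ and $v_2\to\infty$. Suppose that $\re\la_i>\re\la_{i+1}$ for $i=1,2,n-2,n-1$. Then
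\[ \lim_{v\to\infty}e^{(\rho-\la)(v)}\varphi_\la(e^v)=\mathbf c(\la):=\int_{U^-}e^{-(\la+\rho)H(u)}du\ne0 .\]
This is Harish-Chandra's limit, taken along a wall. The expression under the limit equals $\int e^{(\la-\rho)H(e^vye^{-v})-(\la+\rho)H(y)}dy$, over the lower unitriangular matrices $y$ \cite[Ch.~IV, \S6]{Hel}. Write $y=uy_0$ with $u\in U^-$ and $y_0\in L$. For small $\epsilon>0$ the integrand is dominated by the integrable function $e^{-\rho H(y_0)-(\rho+\epsilon\omega)H(y)}$, where $\omega$ is the sum of the four fundamental weights attached to $Q^+$. So dominated convergence applies. By the Gindikin--Karpelevich formula, $\mathbf c(\la)$ is a product of beta functions whose arguments have positive real part, so it is nonzero.

\subsection{Long strings}

\begin{prop}\label{long}
Let $n\ge10$ and let $\Gamma<G$ be discrete and Zariski dense. If some $\la\in\Sigma$ has a string of length at least $\frac n2+5$, then $\Gamma$ is a lattice.
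\end{prop}

\begin{proof}
We argue in four steps.

\paragraph{Step 1 (A limit operator): }
Let $m\ge\frac n2+5$ be the greatest length that occurs, and let $\Sigma_m$ be the set of $\la\in\Sigma$ having a string of length $m$. Let $\la^\circ\in\mf a^+$ be the antisymmetric vector with
\[ \la^\circ_1=\tfrac{m-1}2,\qquad\la^\circ_2=\tfrac{m-3}2,\qquad\la^\circ_i=\tfrac{m-5}2\quad(3\le i\le\tfrac n2).\]
An entry of a string of length at most $n/2$ has real part less than $n/4\le\frac{m-5}2$. Each $\la$ has at most one longer string. Hence $\re\la_i\le\la_i^\circ$ for all $\la\in\Sigma$ and $i\le n/2$.

If $\la\in\Sigma_m$, then $\la=\la^\circ$ on $\mf a_0$ and (S3) applies to $\la$. If $\la\notin\Sigma_m$, then $\re\la_i\le\la^\circ_i-\frac12$ for $i=1,2$. In particular $\Sigma_m$ is open in $\Sigma$, so $\Pi(\Sigma_m)\ne0$.

Put $\kappa=\rho-\la^\circ$ and $P_v=e^{\kappa(v)}S_{\exp v}$ for $v\in\mf a_0$. By (S1), and by (S3) for $\la^\circ$, the functions $e^{\kappa(v)}\varphi_\la(e^v)$ are bounded uniformly on $\Sigma$ as $v\to\infty$. They tend to $\mathbf c(\la)$ on $\Sigma_m$ by (S3), and to $0$ elsewhere by (S1). Therefore $P_v$ converges strongly to a bounded operator $P\neq0$, which preserves positivity.

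\paragraph{Step 2 (Two horospherical measures): }
Let $f=e^{-C\,d(\cdot,x_0)}$ on $M$, with $C$ so large that $f\in L^2(M)$. A multiple of $f$ dominates any bounded function of compact support, so $u:=Pf$ is nonzero. Regard $f$ and $u$ as functions on $\Gamma\bs G$. With $o\in X$ the base point,
\begin{equation}\label{harnack}
f(xg)\le e^{C\,d(o,go)}f(x).
\end{equation}
The measures $\nu_v=e^{\kappa(v)}f(xe^v)\,dx$ on $\Gamma\bs G$ project to $(P_vf)\,dx$ on $M$, so they are locally uniformly bounded as $v\to\infty$. Average them over $T\le v_1-v_2\le2T$, $T\le v_2\le 2T$, and let $\nu^+$ be a weak limit as $T\to\infty$. It has the following properties.
\begin{itemize}
\item It projects to $u\,dx$ on $M$.
\item Right translation by $e^w\in A_0$ multiplies it by $e^{\kappa(w)}$, because it takes $\nu_v$ to $e^{\kappa(w)}\nu_{v-w}$.
\item It is right $U^+$--invariant, by \eqref{harnack} and because $e^{-v}ye^v\to1$ for $y\in U^+$.
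\item It is right $L$--quasi-invariant, by \eqref{harnack} and because $L$ commutes with $A_0$.
\end{itemize}
Let $\nu^-$ be the right translate of $\nu^+$ by the permutation matrix of $(1\ n)(2\ \,n{-}1)$. This matrix lies in $K$, normalizes $L$, inverts $A_0$ and exchanges $U^+$ with $U^-$.

We lift $\nu^\pm$ to $G$. They correspond to $\Gamma$--invariant Radon measures $\bar\nu^\pm$ on $G/U^\pm$, which the right action of $A_0$ scales by reciprocal characters. By quasi-invariance under $L$, the measure $\bar\nu^\pm$ is locally equivalent to the product of Haar measure on $L$ with a measure $\beta^\pm$ on $G/Q^\pm$. The support of $\beta^\pm$ is nonempty and $\Gamma$--invariant, hence Zariski dense.

\paragraph{Step 3 (A finite invariant measure): }
The map
\[ \Theta\colon G\times L\to G/U^+\times G/U^-,\qquad\Theta(g,l)=(glU^+,gU^-),\]
is a diffeomorphism onto the open set lying over the transverse pairs in $G/Q^+\times G/Q^-$. Fix a compact identity neighborhood $L_1\subset L$. For Borel sets $B\subset G$ define
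\[ \m(B)=(\bar\nu^+\otimes\bar\nu^-)\big(\Theta(B\times L_1)\big).\]
This measure is left $\Gamma$--invariant. It is right $A_0$--invariant, since $A_0$ is central in $L$ and the two characters cancel.

The map $g\mapsto(gQ^+,gQ^-)$ is a principal $L$--bundle over the transverse pairs, and $\m$ is locally equivalent to $\beta^+\otimes\beta^-\otimes\mathrm{Haar}_L$. By Zariski density of the supports, $\m\neq0$. The conditional measure of $\m$ on almost every coset $gU^\pm$ is equivalent to the pullback of $\beta^\mp$ under $y\mapsto gyQ^\mp$. So its support is Zariski dense in $U^\pm$.

We claim that $\m$ descends to a finite measure on $\Gamma\bs G$. Let $B\subset G$ be a compact identity neighborhood. For a suitable compact set $B'=KB'K$ and all $g\in G$,
\[ \m(gB)\le\bar\nu^+(gBL_1U^+)\,\bar\nu^-(gBU^-)\le C\,\nu^+(gB')\,\nu^-(gB')=C\Big(\int_{gB'}u\Big)^2 .\]
Integrate over $g\in\Gamma\bs G$. The left side gives $\mathrm{vol}(B)\,\m(\Gamma\bs G)$. The right side is finite because $u\in L^2$.

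\paragraph{Step 4 (High entropy): }
For a nonzero weight $\chi$ of $\mf a_0$ on $\mf{sl}_n$, let $G_\chi$ be the unipotent group whose Lie algebra is the sum of the weight spaces of the positive multiples of $\chi$. We use two theorems of Einsiedler--Katok \cite{EK} on finite $A_0$--invariant measures on $\Gamma\bs G$, in the form given in \cite[Cor.~8.8, Thm.~9.8]{EL}.
\begin{itemize}
\item The leafwise measure on $U^\pm$ is almost everywhere the product of the leafwise measures on the groups $G_\chi\subset U^\pm$.
\item If $\chi,\chi'$ are not proportional, then an ergodic measure is invariant under the commutators of the supports of its leafwise measures on $G_\chi$ and $G_{\chi'}$.
\end{itemize}
Almost every ergodic component of $\m$ has the same leafwise measures as $\m$. By Step 3 and the first theorem, their supports are Zariski dense in every $G_\chi$.

Let $I$ be the stabilizer in $G$ of such a component. For non-proportional $\chi,\chi'$, the groups $G_\chi,G_{\chi'}$ lie in a unipotent group $U'$ that is contracted by a one-parameter subgroup of $A_0$. The closed group $I\cap U'$ is normalized by $A_0$. So it is connected, and therefore Zariski closed. By the second theorem it contains $[G_\chi,G_{\chi'}]$.

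For $3\le i\le n-2$ the elementary matrices satisfy $e_{1i}=[e_{12},e_{2i}]$ and $e_{2i}=[e_{21},e_{1i}]$, and in each bracket the two weights are not proportional. The same holds for the transposes, and with $n,n-1$ in place of $1,2$. These matrices generate $\mf{sl}_n$, so $I=G$. Thus $\Gamma\bs G$ has finite volume.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
By Proposition~\ref{long}, all strings have length at most $m_*=\frac n2+5$. Let $x\ge1$. In a string of length $m$, the number of entries with real part at least $x$ is at most
\[ \max(0,\tfrac m2+1-x)\le\tfrac m{m_*}\max(0,\tfrac{m_*}2+1-x),\]
by convexity in $m$. The lengths add up to $n$. It follows that $\re\la_i\le\frac{m_*}n\rho_i+1$ for $\la\in\Sigma$ and $i\le n/2$. For $v\in\mf a^+$ we have $\rho(v)=\frac14\sum_{i,j}|v_i-v_j|\ge\frac n4\sum_i|v_i|$. Hence $\re\la\le(\frac12+\frac9n)\rho$ on $\mf a^+$, and (S1) gives
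\[ \|S_{\exp v}\|\le C(1+|v|)^Ce^{-(\frac12-\frac9n)\rho(v)}.\]
Put $F(g)=e^{-t\rho(\mu(g))}$. Let $f_0(x)=\sum_\gamma1_B(\gamma x)$, where $B=KBK$ is a compact identity neighborhood. Haar measure has density at most $Ce^{2\rho(v)}$ in polar coordinates. So for $t>\frac32+\frac9n$,
\[ \sum_\gamma F(\gamma)\le C\sum_\gamma\int_B\int_BF(x^{-1}\gamma y)\,dx\,dy=C\int_GF(g)\langle S_gf_0,f_0\rangle\,dg<\infty.\qedhere\]
\end{proof}

From now on $n\ge1000$ and $t=1.51$, so that Theorem~\ref{growth} applies to $F=e^{-t\rho\circ\mu}$. The next corollary will be needed in \S\ref{S:criterion}. Results of this kind go back to Chatterji--Venkataramana \cite{CV}.

\begin{cor}\label{bigblock}
Let $\Gamma<G$ be discrete and Zariski dense. If $\Gamma\bs G$ carries a probability measure invariant under a conjugate of $\SL_m(\R)$ with $m\ge0.8n$, then $\Gamma$ is a lattice.
\end{cor}

\begin{proof}
After translating, the measure $\m$ is invariant under $G_m=\SL_m(\R)$. In the direction $(1,0,\dots,0,-1)$ the volume of $G_m$ grows at rate $2(m-1)$, while $F$ decays at the smaller rate $t(n-1)$. Thus $\int_{G_m}F=\infty$. Choose a compact $B\subset G$ whose image $\bar B$ has measure at least $\frac23$. Then $\m(\bar B\cap\bar Bh^{-1})\ge\frac13$ for all $h\in G_m$, so
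\[ \infty=\int_{G_m}F(h)\,\m(\bar B\cap\bar Bh^{-1})\,dh\le\sup_{x\in B}\sum_\gamma\int_{G_m\cap x^{-1}\gamma B}F(h)\,dh\le C\sum_\gamma F(\gamma).\]
Now apply Theorem~\ref{growth}.
\end{proof}

\section{The width of cycles}\label{S:width}

In this section $n$ is large, $\Delta<G$ is a discrete, torsion-free group with $\sum_{\gamma\in\Delta}F(\gamma)<\infty$, and $M=\Delta\bs X$. We scale the metric so that $d(o,e^vo)=|v|$. Put $j=\lfloor0.32n\rfloor$ and
\begin{equation}\label{kdef}
k=N-\tfrac12j(j-1)=N-0.0512\,n^2+O(n).
\end{equation}

\subsection{A contracting flow}

\begin{lemma}\label{convex}
There are $\eta>0$ and a smooth function $f$ on $M$, with bounded derivatives of orders $1$, $2$ and $3$, such that $\Hess f$ has trace at least $\eta$ on every tangent $k$--plane.
\end{lemma}

\begin{proof}
For $\xi\in K$ consider the scaled Busemann function
\[ b_\xi(go)=\rho H(g^{-1}\xi)=\sum_{i<n}\log\|g^{-1}\xi(e_1\wedge\dots\wedge e_i)\|.\]
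Its gradient has norm $|\rho|$, where $|\rho|^2=(n^3-n)/12$. The eigenvalues of its Hessian are $0$, with multiplicity $n-1$, and the values of the positive roots on $\rho$. The latter are $n-i$ with multiplicity $i$, for $1\le i<n$, and their sum is $2|\rho|^2$. The largest $N-k$ eigenvalues add up to
\[ \sum_{i<j}i(n-i)<0.0403\,n^3<(2-t)|\rho|^2 .\]
So the sum $\tau$ of the smallest $k$ eigenvalues exceeds $t|\rho|^2$.

Let $D=\log\int_Ke^{b_\xi}d\xi$. The formula for $b_\xi$ shows that $D(go)=\rho(\mu(g))+O(1)$. The gradient of $D$ is an average of the vectors $\nabla b_\xi$. Its Hessian is an average of the forms $\Hess b_\xi$ plus a covariance, which is nonnegative. Hence $|\nabla D|\le|\rho|$, and $\Hess D$ has trace at least $\tau$ on $k$--planes. Now put
\[ f(x)=-\frac1t\log\sum_{\gamma\in\Delta}e^{-tD(\gamma x)} .\]
All derivatives of positive order of the $b_\xi$ are uniformly bounded. So the series converges with all its derivatives, and $f$ has bounded derivatives. The form $\Hess f$ is an average of the forms $\Hess(D\circ\gamma)$, minus $t$ times the covariance of the vectors $\nabla(D\circ\gamma)$. Its trace on a $k$--plane is therefore at least $\eta=\tau-t|\rho|^2$.
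\end{proof}

\subsection{A complex of nilpotent groups}

Our $\Delta$--complexes are simplicial, and the stabilizer $\Delta_\sigma$ of a simplex $\sigma$ fixes it pointwise. For such a complex $\Nn$, let $H^\Delta_*(\Nn;V)$ be the homology of $\Nn\times_\Delta X$. The spectral sequence of the skeleta gives, for an invariant subcomplex $\Nn'$ (possibly empty),
\begin{equation}\label{ss}
H_p^\Delta(\Nn,\Nn';V)=0\quad\text{if}\quad p>\dim\sigma+\hd(\Delta_\sigma)\ \text{ for all simplices }\sigma\notin\Nn'.
\end{equation}

\begin{prop}\label{nerve}
Every class in $H_p(\Delta;V)$ lies in the image of $H_p^\Delta(\Nn;V)$ for some $\Delta$--complex $\Nn$ of dimension less than $k$ whose simplex stabilizers are virtually nilpotent.
\end{prop}

\begin{proof}
The class is carried by a compact set $Y_0\subset M$. Let $g$ be the time $s$ map of the flow of $-\nabla f$. By Lemma~\ref{convex}, the singular values $\sigma_1\ge\sigma_2\ge\cdots$ of $dg$ satisfy $\sigma_1\cdots\sigma_k\le e^{-\eta s}$ everywhere.

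We use the covering argument of Douady--Oesterl\'e \cite{DO}. The lift of $g$ to $X$ is bi-Lipschitz and has bounded second derivative. So there is $r_0>0$ such that the image of any ball of radius $r\le r_0$ lies, in normal coordinates, within $r\sigma_k$ of an ellipsoid with semi-axes $r\sigma_i$. This image is covered by at most $C\prod_{i<k}(\sigma_i/\sigma_k)$ balls of radius $Cr\sigma_k$, where $C$ depends only on $N$. Fix $s$ so large that these radii are at most $r$ and their $k$th powers add up to at most $r^k/2$.

Iterating, the $k$--dimensional Hausdorff content of $Y=g^l(Y_0)$ tends to $0$ as $l\to\infty$. Since $g$ is homotopic to the identity, $Y$ still carries our class. By a theorem of Liokumovich--Lishak--Nabutovsky--Rotman \cite{LLNR}, the Urysohn $(k-1)$--width of a compact metric space is at most a constant, depending only on $k$, times the $k$th root of this content. So for large $l$ the space $Y$ has a finite open cover $\{O_i\}$ of multiplicity at most $k$, by sets of diameter less than $\eps_0/4$. Here $\eps_0$ is the Margulis constant of $X$.

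Let $x_i\in X$ lie over a point of $O_i$, and let $\Delta_i$ be generated by the elements of $\Delta$ that move $x_i$ less than $\eps_0/2$. This group is virtually nilpotent by the Margulis lemma. The open sets $\gamma\Delta_iB(x_i,\eps_0/4)$, for $\gamma\in\Delta/\Delta_i$, are disjoint, and they partition the preimage of $O_i$. We obtain an invariant open cover of the preimage $\widetilde Y$ of $Y$, of multiplicity at most $k$. Let $\Nn$ be its nerve.

The vertices of a simplex have distinct indices $i$. So its stabilizer fixes it pointwise and lies in a conjugate of some $\Delta_i$. A partition of unity gives an equivariant map $\widetilde Y\to\Nn$. Hence the inclusion $Y\to M$ factors through $\Nn\times_\Delta X$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{S:proof}

Call a unipotent algebraic subgroup $W<G$, or its Lie algebra, \textbf{rational} if $\Gamma\cap W$ is Zariski dense in $W$. Equivalently, $\Gamma\cap W$ is a cocompact lattice in $W$. We use the following consequence of Auslander's theorem \cite[Thm.~8.24]{Rag}.

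\medskip\noindent
{\bf (A)} A discrete, Zariski dense subgroup of a real algebraic group $S$ has discrete image in $S/\Rad S$.

\medskip\noindent
Indeed, the identity component of the closure of the image is solvable, and by Zariski density it is normal.

Put $E=\R^n$. The next proposition is proved in \S\ref{S:criterion}.

\begin{prop}[{\bf Arithmeticity criterion}]\label{criterion}
There is $\eps>0$ such that the following holds for all large $n$. Let $\Gamma<G$ be discrete and Zariski dense. Let $S<G$ be a Zariski connected algebraic subgroup in which $\Gamma\cap S$ is Zariski dense. Let $\mf p\subset\mf{gl}_n$ be the stabilizer of a composition series of the $S$--module $E$, and let $\mf u\subset\mf p$ be the ideal acting trivially on the composition factors. Suppose that the Lie algebra $\mf s$ of $S$ has ideals $\mf w\subset\mf u_1$ contained in $\mf u$ such that:
\begin{enumerate}
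\item[(i)] $\mf w$ is rational and contains $[\mf s,\mf u_1]$;
\item[(ii)] $\dim\mf u_1\ge0.05\,n^2$;
\item[(iii)] $\mf l+\mf u_1$ has codimension at most $\eps n^2$ in $\mf p$, where $\mf l$ is a semisimple Levi subalgebra of $\mf s$.
\end{enumerate}
Then $\Gamma$ is a lattice.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem~\ref{growth}, Proposition~\ref{nerve} applies to every subgroup of $\Gamma$.

\paragraph{The case without parabolic elements.}
A virtually nilpotent group of semisimple matrices is virtually contained in a torus. If it is discrete and torsion-free, its homological dimension is at most $n-1$. Proposition~\ref{nerve} and \eqref{ss} give $\hd(\Gamma)<k+n$. By \eqref{kdef} this is less than $\frac9{10}N$ for large $n$, which proves (b).

\paragraph{The general case.}
Let $c=\min(10^{-3},\eps/3)$, and suppose that $\hd(\Gamma)>(1-c)N$. We will verify the hypotheses of Proposition~\ref{criterion}, which gives a contradiction.

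For $\Delta<\Gamma$, let $\ell(\Delta)$ be the length of $E$ as a $\Delta$--module. Choose $\Delta$ so that $\hd(\Delta)+\ell(\Delta)$ is maximal. Then
\begin{equation}\label{big}
\hd(\Delta)\ge N-cn^2-n .
\end{equation}
Homology commutes with direct limits, and $\hd(\Delta)$, being finite, is unchanged on passing to a subgroup of finite index. Passing to a subgroup cannot decrease $\ell$. So we may assume that $\Delta$ is finitely generated and that its Zariski closure $S$ is connected. By Selberg's lemma we may also assume that its image $\bar\Delta$ in $S/R$ is torsion-free, where $R=\Rad S$. By (A), $\bar\Delta$ is discrete.

Fix a composition series of $E$, with factors $E_i$ of dimensions $m_i$. Let $U$ be the subgroup of $\GL_n(\R)$ that preserves it and acts trivially on $\bigoplus E_i$. Then $S\cap U$ is the unipotent radical of $S$, and $R/(S\cap U)$ is a central torus in $S/(S\cap U)$.

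Let $h=\hd(\Delta\cap R)$, and let $U_1$ be the intersection of $U$ with the Zariski closure of $\Delta\cap R$. This closure is, up to finite index, an extension of a torus by $U_1$. The symmetric space of $S/R$ has dimension at most $\frac12(\dim\mf l+n)$. Hence
\begin{equation}\label{hbound}
h\le\dim U_1+n,\qquad\hd(\Delta)\le h+\tfrac12(\dim\mf l+n).
\end{equation}

We claim that
\begin{equation}\label{claim}
\hd(\Delta)<k+h+n .
\end{equation}
Suppose not. Take a nonzero class of degree $p=\hd(\Delta)$, and let $\Nn$ be given by Proposition~\ref{nerve}. For a simplex $\sigma$, the identity component of the Zariski closure of $\Delta_\sigma$ is the product of a torus and a unipotent group $U_\sigma$. The group $U_\sigma$ can only grow when $\sigma$ is replaced by a face. So the simplices with $U_\sigma\not\subset U$ form an invariant subcomplex $\Nn'$.

If $\sigma\notin\Nn'$, then the image of $\Delta_\sigma$ in $\bar\Delta$ is virtually contained in a torus, so $\hd(\Delta_\sigma)\le h+n$. By \eqref{ss}, our class comes from $H_p^\Delta(\Nn';V)$.

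Let $\mathcal B$ be the order complex of the poset of proper subspaces $\bigoplus E_i'\subset\bigoplus E_i$ with $0\ne E_i'\subset E_i$ for all $i$. For $\sigma\in\Nn'$, the fixed space of $U_\sigma$ in $\bigoplus E_i$ belongs to this poset, and it depends monotonically on $\sigma$. This defines an equivariant simplicial map from the barycentric subdivision of $\Nn'$ to $\mathcal B$. So our class comes from $H_p^\Delta(\mathcal B;V)$.

The stabilizer of a simplex $\tau$ of $\mathcal B$ satisfies $\ell(\Delta_\tau)\ge\ell(\Delta)+\dim\tau+1$. By the choice of $\Delta$, this forces $\dim\tau+\hd(\Delta_\tau)<p$. Then $H_p^\Delta(\mathcal B;V)=0$ by \eqref{ss}. This contradiction proves \eqref{claim}.

Let $W$ be the Zariski closure of $[\Delta,\Delta\cap R]$. It is a rational normal subgroup of $S$ with $[S,U_1]\subset W\subset U_1$. This gives (i). Combining \eqref{kdef}, \eqref{big}, \eqref{hbound} and \eqref{claim} gives $\dim U_1\ge(0.0512-c)n^2-O(n)$, and hence (ii). Finally, $N+1=\dim U+\frac12(\sum m_i^2+n)$, so \eqref{big} and \eqref{hbound} give
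\[ (\dim U-\dim U_1)+\tfrac12\Big(\sum m_i^2-\dim\mf l\Big)\le cn^2+2n+1 .\]
Both terms on the left are nonnegative, and $\dim\mf p=\dim U+\sum m_i^2$. So $\mf l+\mf u_1$ has codimension at most $3cn^2$ in $\mf p$, which is (iii).
\end{proof}

\section{The homological dimension spectrum of a cocompact lattice}\label{S:spectrum}

Here and in \S\ref{S:criterion} we use the following consequence of Dynkin's classification \cite{Dyn}.

\medskip\noindent
{\bf (D)} An irreducible subalgebra of $\mf{gl}_m(\R)$ of dimension greater than $\frac12m(m+1)+1$ contains $\mf{sl}_m(\R)$.

\begin{proof}[Proof of Corollary \ref{spectrum}]
By Margulis's theorem, $\Lambda$ is commensurable with the projection to $G$ of $\mathbf G(\mathbb Z)$, for a $\Q$--anisotropic group $\mathbf G$ that differs from $G$ by compact factors. Every $\Q$--subgroup of $\mathbf G$ is reductive. So the identity component $S$ of the Zariski closure of $\Gamma$ in $G$ is reductive, and its symmetric space has dimension at least $\hd(\Gamma)>\frac9{10}N$.

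Let $m$ be the largest dimension of an irreducible summand of the $S$--module $E$. The symmetric space of $S$ has dimension at most $n(m+1)/2$, so $m>0.89n$. The image of $S$ in $\GL_m(\R)$ then has a symmetric space of dimension greater than $0.44n^2$, so this image has dimension greater than $0.87n^2$. By (D), after conjugation $S=\SL_m(\R)\cdot S'$ with $S'$ in the centralizer of $\SL_m(\R)$.

No other simple factor of $S$ has type $A_{m-1}$. So this decomposition is the projection of one defined over $\Q$. A subgroup $\Gamma'$ of finite index in $\Gamma$ therefore lies in $\Lambda_1\times\Lambda_2$, where $\Lambda_1=\Lambda\cap\SL_m(\R)$ is a cocompact lattice in $\SL_m(\R)$ and $\Lambda_2=\Lambda\cap S'$. With $j=n-m$ we have $\hd(\Lambda_2)\le\frac12j(j+1)$, which gives the upper bound.

The projection $\Gamma_1$ of $\Gamma'$ to $\Lambda_1$ is Zariski dense in $\SL_m(\R)$ and has no parabolic elements. If it had infinite index, Theorem~\ref{main}(b) would give
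\[ \hd(\Gamma)\le\tfrac9{10}N_m+\tfrac12j(j+1)\le\tfrac9{10}N .\]
So $\Gamma_1$ is a lattice. Its normal subgroup $\Gamma'\cap\Lambda_1$ is nontrivial, because $\Gamma'$ is too large to embed in $\Lambda_2$. By Margulis's normal subgroup theorem it has finite index. Thus $\Gamma\cap\SL_m(\R)$ is the required normal subgroup, and $\hd(\Gamma)\ge N_m$.

In a division algebra, $\gamma-1$ is invertible for every $\gamma\ne1$. This forces $m=n$.
\end{proof}

\section{Proving the arithmeticity criterion}\label{S:criterion}

Throughout, $\Gamma<G$ is discrete and Zariski dense. We identify $\mf{gl}_n$ with $E\otimes E^*$. A \textbf{block} is a subalgebra $A\otimes\Phi$, where $0\ne A\subset E$ and $0\ne\Phi\subset A^\perp$. The automorphism $g\mapsto{}^tg^{-1}$ exchanges the roles of $A$ and $\Phi$. \textbf{Generic} means lying in a suitable nonempty Zariski open subset of $G$. We use the following facts.

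\medskip\noindent
{\bf (BM)} (\cite{Oh,BM}) Let $m\ge3$. A discrete, Zariski dense subgroup of $\SL_m(\R)$ that contains a lattice of the unipotent radical of a proper parabolic subgroup is a lattice.

\smallskip\noindent
{\bf (R1)} If $W$ is rational, then $\log(\Gamma\cap W)$ spans a $\Q$--form of $\mf w$, and every subalgebra defined over $\Q$ is rational \cite[Ch.~II]{Rag}. This applies to the center and to $[\mf w,\mf w]$. If moreover $\Gamma\cap S$ is Zariski dense in $S$ and $[S,W]$ is unipotent, then $[S,W]$ is rational.

\smallskip\noindent
{\bf (R2)} If $\Gamma\cap S$ is Zariski dense in $S$ and $W<S$ is rational, then $W\cap\Rad S$ is rational. This follows from (A), since $\Gamma\cap W$ has discrete image in $W/(W\cap\Rad S)$.

\smallskip\noindent
{\bf (R3)} If $W$ and $Z$ are rational, then so is the centralizer of $Z$ in $W$. Indeed, the centralizer $C(Z)$ in $G$ is that of a finite subset of $\Gamma$. So its orbit in $\Gamma\bs G$ is closed \cite[Lemma~1.14]{Rag}, and meets the compact orbit of $W$ in a compact set.

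\smallskip\noindent
{\bf (R4)} Let $Y,Y'$ be subspaces of a representation of $G$. The span of the spaces $\gamma Y\cap Y'$, over generic $\gamma\in\Gamma$, is invariant under the stabilizer of $Y'$ in $G$. Indeed, $g\mapsto gY\cap Y'$ is a morphism on the open set where the dimension is least. By Zariski density, the span is the same as the span over this whole open set.

\subsection{Four lemmas}

The first lemma is linear algebra. Let $F_1\subset\dots\subset F_n=E$ be a full flag.

\begin{lemma}\label{blocks}
Let $p<q$. Let $\mf x\subset F_p\otimes F_p^\perp$ and $\mf y\subset F_q\otimes F_q^\perp$ be subspaces of codimension at most $e$. Then the span of $[\mf x,\mf y]$ contains $A\otimes\Phi$, for some $A\subset F_p$ and $\Phi\subset F_q^\perp$ of codimension at most $2e/(q-p)$.
\end{lemma}

\begin{proof}
For $x\in\mf x$ and $y\in\mf y$ we have $[x,y]=xy\in\Hom(E/F_q,F_p)$. Let $\mathcal T\subset\Hom(F_p,E/F_q)$ be the annihilator of these products under the trace pairing. If $T$ has rank $\varrho$, then the bilinear form $\tr(Txy)$ on $(F_p\otimes F_p^\perp)\times(F_q\otimes F_q^\perp)$ has rank $\varrho(q-p)$. For $T\in\mathcal T$ it vanishes on $\mf x\times\mf y$, so $\varrho(q-p)\le2e$.

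Let $T_0\in\mathcal T$ have maximal rank. As in Flanders \cite{Fla}, every $T\in\mathcal T$ maps $\ker T_0$ into $\im T_0$, since otherwise $T_0+sT$ would have larger rank for small $s\ne0$. Take $A=\ker T_0$ and $\Phi=(\im T_0)^\perp$.
\end{proof}

\begin{lemma}\label{unbalanced}
If some rational block $A\otimes\Phi$ has $\dim A\ne\dim\Phi$, then $\Gamma$ is a lattice.
\end{lemma}

\begin{proof}
We may assume that $\dim A<\dim\Phi$. For generic $\gamma\in\Gamma$, put $A_2=\gamma A$ and $\Phi_2=\gamma\Phi$. Then $A\cap A_2=0$, and the restriction maps $\Phi\to A_2^*$ and $\Phi_2\to A^*$ are onto.

Let $S$ be the algebraic group generated by the two rational blocks $A\otimes\Phi$ and $A_2\otimes\Phi_2$. It acts on $A\oplus A_2$ as the full special linear group, and trivially on the quotient of $E$. So the kernel of the first action is $\Rad S$. By (R2), the nonzero block $A_2\otimes(\Phi_2\cap A^\perp)$ is rational.

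This block normalizes $A\otimes A^\perp$, and its brackets with $A\otimes\Phi$ span $A\otimes(\Phi_2\cap A^\perp)$. Hence the latter is contained in the Lie algebra of the Zariski closure of $\Gamma\cap\exp(A\otimes A^\perp)$. By (R4), the spaces $\gamma\Phi\cap A^\perp$ span $A^\perp$. So $A\otimes A^\perp$ is rational, and (BM) applies.
\end{proof}

\begin{lemma}\label{balanced}
Let $A\otimes\Phi$ be a rational block. Let $A\subset B\subset\Phi^\perp$ and $\Phi\subset\Psi\subset A^\perp$ satisfy
\[ \dim(\Phi^\perp/B)+\dim(A^\perp/\Psi)\le0.2n .\]
If $\mf w_1=A\otimes\Psi+B\otimes\Phi$ is rational, then $\Gamma$ is a lattice.
\end{lemma}

\begin{proof}
By Lemma~\ref{unbalanced} we may assume that $\dim A=\dim\Phi$. For generic $\gamma\in\Gamma$, the spaces $A_2=\gamma A$ and $\Phi_2=\gamma\Phi$ pair perfectly with $\Phi$ and $A$ respectively. Then $E=A\oplus A_2\oplus J$, where $J=\Phi^\perp\cap\Phi_2^\perp$. Accordingly $B=A\oplus B_0$ and $\Psi=\Phi\oplus\Psi_0$, with $B_0\subset J$ and $\Psi_0\subset J^*$. Put
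\[ Y=A\oplus A_2\oplus B_0,\qquad Y_1=B_0\cap\Psi_0^\perp,\qquad m=\dim(Y/Y_1).\]
The pairing of $B_0$ with $\Psi_0$ has rank at least $\dim J-0.2n$, so $m\ge0.8n$.

Let $S$ be the algebraic group generated by $\mf w_1$ and $A_2\otimes\Phi_2$. Then $\Gamma\cap S$ is Zariski dense in $S$. The group $S$ acts trivially on $Y_1$ and on $E/Y$. On $Y/Y_1$, the algebra $\mf w_1$ acts as the full nilradical of the stabilizer of the flag $A\subset B/Y_1$. Together with $A_2\otimes\Phi_2$ it generates $\mf{sl}(Y/Y_1)$. Thus $R=\Rad S$ is unipotent and $S/R=\SL_m(\R)$. By (A) and (BM), the image $\bar\Gamma$ of $\Gamma\cap S$ in $S/R$ is a lattice.

Let $R_1$ be the Zariski closure of $\Gamma\cap R$, a normal subgroup of $S$. Then $\bar\Gamma$ has a homomorphism to $S/R_1$ with Zariski dense image. By Margulis \cite[Ch.~IX, Thm.~6.15]{Mar}, the Zariski closure of any real linear image of a lattice in $\SL_m(\R)$, $m\ge3$, is semisimple. So $R_1=R$, and $\Gamma\cap S$ is a lattice in $S$.

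A Levi subgroup of $S$ acts on $E$ as the standard representation of $\SL_m(\R)$ plus a trivial one. It preserves the finite invariant measure on $(\Gamma\cap S)\bs S$. Now apply Corollary~\ref{bigblock}.
\end{proof}

\begin{lemma}\label{small}
Let $\mf w$ be rational, with center $\mf z$. Let $A$ be the span of the images, and $B$ the intersection of the kernels, of the elements of $\mf z$. Put $d=\dim A+\dim(E/B)$. Suppose that $d\le0.1n$, that $\dim\mf w>dn$, and that $\mf w$ contains a block $A_*\otimes\Phi_*$ with $\dim A_*,\dim\Phi_*>d$. Then $\Gamma$ is a lattice.
\end{lemma}

\begin{proof}
Let $W=\exp\mf w$ and $Z=\exp\mf z$. Let $S_Z$ be the group of $g\in G$ with $g-1\in B\otimes A^\perp$. It is a normal subgroup of the centralizer $C(Z)$. Put $A_1=A\cap B$ and $\Phi_1=A^\perp\cap B^\perp$, and choose a complement $J$ to $A_1$ in $B$. Then $S_Z=\SL(J)\ltimes U_Z$, where
\begin{equation}\label{uz}
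\mf u_Z=A_1\otimes A^\perp+B\otimes\Phi_1\cong(A_1\otimes J^*)\oplus(J\otimes\Phi_1)\oplus(A_1\otimes\Phi_1).
\end{equation}

\paragraph{Step 1 ($\Gamma\cap S_Z$ is Zariski dense in $S_Z$): }
For generic $\gamma\in\Gamma$, the group $W_\gamma=\gamma W\gamma^{-1}$ preserves a generic full flag $(F_i)$. Let $z$ belong to a fixed basis of $\mf z$, and let $\varrho\le n/2$ be its rank. An element $u\in W_\gamma$ that commutes with $z$ preserves the two full flags
\[ z(F_i)\qquad\text{and}\qquad F_{n-\varrho+i}\cap\im z\qquad(1\le i\le\varrho)\]
of $\im z$. These flags are opposite for generic $(F_i)$, because they can be prescribed independently once $F_\varrho\subset F_{n-\varrho}$ have been chosen. Since $u$ is unipotent, it is trivial on $\im z$, and hence also on $E/\ker z$. Therefore $W_\gamma\cap C(Z)=W_\gamma\cap S_Z$. By (R3) this group is rational.

By (R4), the spaces $\Ad(\gamma)\mf w\cap\mf s_Z$ span an ideal of $\mf s_Z$. They are nonzero, because $\dim\mf w>dn$. They meet $\mf u_Z$ trivially, because generic conjugates of two maximal unipotent subgroups are opposite. So the ideal maps onto $\mf{sl}(J)$. It then contains a Levi subalgebra, and by \eqref{uz} it is all of $\mf s_Z$.

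\paragraph{Step 2 (Noncentral elements of $W\cap U_Z$): }
A unipotent group has a fixed point in any nonempty closed invariant subset of a real projective space. Apply this to the set of blocks in $\mf w$ of the given dimensions. We may then assume that $A_*$ and $\Phi_*$ are $W$--invariant. Choose nonzero $W$--fixed vectors $a\in A_*$ and $\phi\in\Phi_*$. Then $a\otimes\phi\in\mf z$, so $a\in A_1$ and $\phi\in\Phi_1$.

Since $\dim\Phi_*>d$, there is $\psi\in\Phi_*\cap A^\perp$ outside $B^\perp$. Likewise there is $b\in A_*\cap B$ outside $A$. The elements $a\otimes\psi$ and $b\otimes\phi$ lie in $\mf w\cap\mf u_Z$. They have nonzero components in the first and second summands of \eqref{uz} respectively.

\paragraph{Step 3 (Taking commutators): }
Let $S$ be the Zariski closure of $\Gamma\cap C(Z)$. It contains $W$, and by Step 1 it contains $S_Z$ as a normal subgroup. By (R2), the group $W_2=W\cap\Rad S$ is rational. It contains $W\cap U_Z$.

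The group $[S_Z,W_2]$ is connected, solvable and normal in $S_Z$. So it lies in $U_Z$, and it is rational by (R1). Its Lie algebra is an $\mf{sl}(J)$--submodule of \eqref{uz}. It is therefore the sum of $A'\otimes J^*$, $J\otimes\Phi'$ and a subspace of $A_1\otimes\Phi_1$, for some $A'\subset A_1$ and $\Phi'\subset\Phi_1$. By Step 2, $A'$ and $\Phi'$ are nonzero.

Taking the commutator with $S_Z$ once more shows that $A'\otimes A^\perp+B\otimes\Phi'$ is rational. So is its derived algebra $A'\otimes\Phi'$. Now apply Lemma~\ref{balanced}, in which the two codimensions add up to at most $d$.
\end{proof}

\subsection{Proof of Proposition \ref{criterion}}

\begin{proof}[Proof of Proposition \ref{criterion}]
Put $e=\eps n^2$ and $m_0=\lceil3\sqrt e\,\rceil$. All inequalities below hold once $\eps$ is small and $n$ is large. Let $E_1,\dots,E_\ell$ be the composition factors, from the bottom up, and let $m_i=\dim E_i$. Refine the composition series to a full flag $(F_i)$. Note that $\mf u_1$ has codimension at most $e$ in $\mf u$.

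\paragraph{Step 1 (A large block): }
Since $\dim\mf u\ge0.05n^2$, no factor has dimension $0.96n$ or more. So some term $F_p$ of the composition series has $0.02n\le p\le0.98n$. After applying $g\mapsto{}^tg^{-1}$ if necessary, we may assume that $p\le n/2$. Apply Lemma~\ref{blocks} with $q=\lceil3n/4\rceil$ and
\[ \mf x=\mf u_1\cap(F_p\otimes F_p^\perp),\qquad\mf y=(\mf l+\mf u_1)\cap(F_q\otimes F_q^\perp).\]
By (i), $\mf w$ contains a block $A_*\otimes\Phi_*$ with $\dim A_*,\dim\Phi_*\ge0.01n$.

\paragraph{Step 2 (The large factors): }
The group $\Gamma\cap S$ preserves the $\Q$--form of $\mf w$. So the image of $\mf s$ in $\mf{gl}(\mf w)$ is defined over $\Q$. Levi subalgebras are conjugate, so we can choose $\mf l$ such that its image is also defined over $\Q$. Fix an $\mf l$--invariant splitting $E=\bigoplus E_i$ of the composition series. Then $\mf l$ has codimension at most $e$ in $\bigoplus\mf{gl}(E_i)$.

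Call $i$ \textbf{large} if $m_i\ge m_0$. In that case $\mf l\cap\mf{gl}(E_i)$ is an ideal of $\mf l$ of dimension at least $\frac89m_i^2$. By (D), $\mf l$ projects onto $\mf{sl}(E_i)$, so this ideal is $\mf h_i:=\mf{sl}(E_i)$. The complexifications of the $\mf h_i$ are exactly the simple ideals of $\mf l_\C$ of rank at least $m_0-1$. Let $\mf h$ be the sum of the $\mf h_i$.

For large $i$, hypothesis (i) shows that $\mf w_i:=[\mf h_i,\mf w]$ equals $[\mf h_i,\mf u_1]$. It has codimension at most $e$ in $[\mf h_i,\mf u]$. Hence
\begin{equation}\label{wi}
\mf w_i=(E_i\otimes\Psi_i)\oplus(B_i\otimes E_i^*),\qquad\dim\Psi_i+\dim B_i\ge n-m_i-e/m_i>0,
\end{equation}
for some $\Psi_i\subset\bigoplus_{j>i}E_j^*$ and $B_i\subset\bigoplus_{j<i}E_j$. If $i<j$ are both large, then $E_i\otimes E_j^*$ is an irreducible $\mf h$--submodule of $\mf u$, of multiplicity one and dimension greater than $e$. So it lies in $\mf w$.

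Each $\mf h_i$ acts faithfully on $\mf w$. Therefore $\mathrm{Aut}(\C/\Q)$ permutes the complexifications of the $\mf h_i$, and those of the $\mf w_i$ along with them. Call a large index $i$ \textbf{one-sided} if $\Psi_i=0$ or $B_i=0$. This says that $\mf w_i$ is an isotypic $\mf h_i$--module, which is a Galois invariant property. Only the first large index can have $B_i=0$, and only the last can have $\Psi_i=0$.

\paragraph{Step 3 (There is a one-sided index): }
Its Galois orbit has one or two elements. Suppose first that the orbit is $\{i\}$. Then $\mf w_i$ is a rational block $A\otimes\Phi$, and $\dim A+\dim\Phi\ge n-e/m_0$ by \eqref{wi}. Lemma~\ref{balanced} applies with $B=A$ and $\Psi=\Phi$.

Suppose next that the orbit is $\{i,j\}$ with $i<j$. Then $B_i=0$ and $\Psi_j=0$, and the subalgebras
\[ \mf w_i\cap\mf w_j=E_i\otimes E_j^*,\qquad\mf w_i+\mf w_j=E_i\otimes\Psi_i+B_j\otimes E_j^*\]
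are defined over $\Q$. By \eqref{wi}, Lemma~\ref{balanced} applies again, since the two codimensions add up to at most $2e/m_0$.

\paragraph{Step 4 (There is no one-sided index): }
This includes the case where no index is large. We first show that the center $\mf z$ of $\mf w$ commutes with $\mf h$. If not, then the $\mf h$--module $\mf z$ contains $E_i\otimes\psi$ or $b\otimes E_i^*$, for some large $i$ and some nonzero $\psi\in\Psi_i$ or $b\in B_i$. Both $\Psi_i$ and $B_i$ are nonzero, and
\[ [b\otimes\phi,\,x\otimes\psi]=\phi(x)\,b\otimes\psi\qquad(b\in B_i,\ \phi\in E_i^*,\ x\in E_i,\ \psi\in\Psi_i).\]
So neither subspace is central. Thus $\mf z$ commutes with $\mf h+\mf w$.

The algebra $\mf h+\mf u_1$ contains a subspace of codimension at most $e_1=e+m_0n$ in the strictly upper triangular algebra of $(F_i)$. Its brackets lie in $\mf h+\mf w$. Put $w=\lceil\sqrt{e_1}\,\rceil$, and apply Lemma~\ref{blocks} with $q=n-2w-1$ and $p=q-w$. We find a block $A\otimes\Phi\subset\mf h+\mf w$ with $\dim A\ge n-5w-1$.

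A nilpotent matrix that commutes with $A\otimes\Phi$ kills $A$. So the common kernel of $\mf z$ has codimension at most $5w+1$. Dually, the images of the elements of $\mf z$ span a space of dimension at most $5w+1$. In the notation of Lemma~\ref{small},
\[ d\le10w+2<10^{-4}n .\]
By Step 1, $\dim\mf w\ge10^{-4}n^2>dn$ and $\dim A_*,\dim\Phi_*>d$. So Lemma~\ref{small} shows that $\Gamma$ is a lattice.
\end{proof}

\end{document}
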